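\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{IntroMain}{Theorem~\ref{Thm:Main}}
\newtheorem*{IntroCT}{Corollary~\ref{Cor:CT}}
\newtheorem*{IntroBounded}{Theorem~\ref{Thm:Bounded}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\bdy}{\partial}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\cover}[1]{\widetilde{#1}}

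\begin{document}

\title[From flows to convergence actions]{From pseudo-Anosov flows to convergence actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $M$ is a finite-volume hyperbolic three-manifold, obtained by removing finitely many (perhaps zero) closed orbits of a pseudo-Anosov flow.
We prove that $\pi_1(M)$ acts on the flow two-sphere as a geometrically finite convergence group.
There is one necessary exception: $M$ is closed and the flow is an $\RR$--covered Anosov flow.
Manning, Schleimer, and Segerman proved this for veering triangulations, which is the case where $M$ has cusps and retains no singular orbits and no perfect fits.

The main step is a bound on free homotopy classes of closed orbits.
It implies that a pseudo-Anosov flow on a closed hyperbolic three-manifold is quasigeodesic if and only if it is not an $\RR$--covered Anosov flow.
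\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Suppose that $\varphi$ is a pseudo-Anosov flow on a closed three-manifold $N$.
Let $\kappa$ be a finite union of closed orbits and set $M = N - \kappa$.
The orbits in the universal cover of $M$ form a plane with two foliations, and this plane has a circle at infinity.
Identifying the endpoints of each leaf gives a space $S^2(\varphi,\kappa)$ with an action of $\pi_1(M)$.
We call it the \emph{flow two-sphere}, although nothing in the definition makes it a sphere.
When $M$ is hyperbolic, one asks whether this space is $\bdy\HH^3$.
If it is, then the quotient map is an equivariant sphere-filling curve, called a \emph{Cannon--Thurston map}.

Suppose first that $\kappa$ is empty.
The answer is positive for suspensions, by Cannon and Thurston~\cite{CT}, and for flows without perfect fits, by Fenley~\cite{Fen12}.
More generally, Fenley~\cite{Fen16} gives a positive answer whenever the free homotopy classes of closed orbits have bounded size.
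He also shows that this condition holds exactly when the flow is quasigeodesic.
(Frankel~\cite{Fra} constructs Cannon--Thurston maps for all quasigeodesic flows.)
The condition fails for $\RR$--covered Anosov flows~\cite{Fen94}.
In~\cite{Fen22} Fenley asks which pseudo-Anosov flows are quasigeodesic, and proves that among \emph{Anosov} flows there are no other exceptions.
To our knowledge the question has remained open for flows with singular orbits; compare the introduction of~\cite{CL}.

Suppose now that $\kappa$ is not empty.
For the fibred case see Bowditch~\cite{Bow07}.
Manning, Schleimer, and Segerman~\cite{MSS} go beyond fibrations.
For any finite veering triangulation they prove that the action on the \emph{veering two-sphere} is a geometrically finite convergence action, and deduce that this sphere is $\bdy\HH^3$.
In the language of flows they make two assumptions: $\kappa$ contains every singular orbit, and $\varphi$ has no perfect fits relative to $\kappa$.
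See Remark~\ref{Rem:Veering}.

\subsection{Our results}

We remove both assumptions of~\cite{MSS}, as well as the boundedness assumption of~\cite{Fen16}.
Anosov flows count as pseudo-Anosov.
Orbits in $\kappa$, but no others, are allowed to have a single prong.

\begin{IntroMain}
Suppose that $\varphi$ is a pseudo-Anosov flow on a closed three-manifold $N$.
Suppose that $\kappa$ is a finite union of closed orbits and that $M = N - \kappa$ is hyperbolic of finite volume.
If $\kappa$ is empty, suppose that $\varphi$ is not an $\RR$--covered Anosov flow.
Then $S^2(\varphi,\kappa)$ is a two-sphere, on which $\pi_1(M)$ acts as a geometrically finite convergence group.
The maximal parabolic subgroups are exactly the cusp subgroups.
\end{IntroMain}

The exception cannot be removed, nor can $M$ be allowed to be toroidal (Remark~\ref{Rem:Sharp}).
As in~\cite{MSS}, Yaman's theorem now identifies the sphere.

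\begin{IntroCT}
With the same hypotheses, $S^2(\varphi,\kappa)$ is equivariantly homeomorphic to $\bdy\HH^3$.
The resulting Cannon--Thurston map has countably infinite fibres over the parabolic points, and fibres of uniformly bounded size elsewhere.
\end{IntroCT}

The closed and cusped cases both rest on the following.

\begin{IntroBounded}
Suppose that $\varphi$ is a pseudo-Anosov flow on a closed hyperbolic three-manifold, and is not an $\RR$--covered Anosov flow.
Then there is a uniform bound on the number of closed orbits in a free homotopy class.
Hence $\varphi$ is quasigeodesic.
\end{IntroBounded}

Together with~\cite{Fen94}, this answers Fenley's question in full.
By~\cite{Fen09}, it also gives the continuous extension property for every foliation almost transverse to such a flow.

The plan of taking limits of long strings of lozenges, and then examining an outermost limit, comes from~\cite{Fen22}.
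We do not use the results of that paper, so we obtain a new proof of its main theorem.
In place of its analysis of essential laminations we use a finiteness criterion (Proposition~\ref{Prop:Finite}).
We do rely on~\cite{Fen16}, in both the closed and the cusped case; what we need is stated as Theorem~\ref{Thm:Fenley}.

\subsection{Outline}

Sections~\ref{Sec:Planes} and~\ref{Sec:Orbit} review bifoliated planes and orbit spaces.
In Section~\ref{Sec:Rectangles} we study limits of rectangles.
Section~\ref{Sec:Finite} contains the finiteness criterion, which we use twice in Section~\ref{Sec:Strings} to prove Theorem~\ref{Thm:Bounded}.

We then turn to the cusped case.
In Section~\ref{Sec:Sphere} we apply Theorem~\ref{Thm:Bounded} to a branched cover and show that the flow two-sphere is a sphere.
Section~\ref{Sec:Convergence} gives the convergence property.
In Section~\ref{Sec:GeomFinite} we obtain geometric finiteness from a homology computation, which replaces the constructions of conical limit points in~\cite{MSS}.
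Section~\ref{Sec:Proof} assembles the pieces.

\section{Bifoliated planes}
\label{Sec:Planes}

\subsection{Definitions}

A \emph{bifoliated plane} is an oriented plane $P$ with two transverse foliations, called \emph{vertical} and \emph{horizontal}.
We allow a closed discrete set of singular points, at most one in each leaf, where both foliations have $k \geq 3$ prongs.
We write $V(x)$ and $H(x)$ for the leaves through $x$.
We use \emph{prong} for the half-leaves at any point, singular or not.
Standard index arguments give three facts~\cite{BM}.
Leaves are properly embedded.
A vertical and a horizontal leaf meet at most once.
A disc bounded by four leaf segments, alternately vertical and horizontal, is foliated as a product.

A \emph{rectangle} is the image of an embedding of $(0,1)^2$ that preserves the orientation and both foliations.
Its maximal leaf segments are its \emph{cross-sections}.
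A rectangle has compass directions, well defined up to a half-turn.
If $I$ and $J$ are horizontal and vertical cross-sections, then the rectangle consists of the points $V(s) \cap H(t)$ with $s \in I$ and $t \in J$; we denote it by $I \times J$.
\emph{Compact rectangles} are defined in the same way, using $[0,1]^2$.

Every point $x$ has small compact neighbourhoods cut out by regular leaves, one crossing each prong at $x$.
We call these \emph{polygons}.
The prongs cut a polygon into compact rectangles, its \emph{sectors}.
A polygon is an intersection of half-planes bounded by leaves.
So it meets each leaf in a connected set, and it is \emph{convex}: if it contains $a$ and $b$ then it contains $V(a) \cap H(b)$.

A \emph{ray} is a properly embedded half-line in a leaf.
When counting rays we identify those that agree outside a compact set.
Suppose that $[0,1]^2$, minus one corner, is properly embedded in $P$, respecting the foliations.
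Then the two rays in its boundary make a \emph{perfect fit}.
An \emph{infinite product region} is a properly embedded copy of $[0,1] \times [0,\infty)$, foliated as a product.
Two distinct leaves of one foliation are \emph{non-separated} if some sequence of leaves converges to both.

\subsection{The disc and the pre-sphere}

The following goes back to Mather and Fenley; this version is~\cite[Theorem~3 of the arXiv version]{Bon}.

\begin{theorem}
\label{Thm:Disc}
There is a unique compactification of $P$ to a closed disc $\cl{P} = P \cup S^1(P)$ with the following properties.
Every ray converges to a point of $S^1(P)$.
At most countably many rays end at any one point.
Uncountably many rays end in any open interval. \qed
\end{theorem}

By uniqueness, automorphisms of $P$ extend to $\cl{P}$.
A \emph{closed leaf} means the closure of a leaf in $\cl{P}$.

\begin{definition}
The \emph{pre-sphere} is the double of $\cl{P}$ along $S^1(P)$.
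We draw the closed vertical leaves in its upper hemisphere and the closed horizontal leaves in its lower hemisphere.
Lying in a common closed leaf generates an equivalence relation on the pre-sphere.
We call its equivalence classes simply \emph{classes}.
We denote the induced quotient of $S^1(P)$ by $S^2(P)$.
\end{definition}

This is the construction of~\cite{CT, Fen12, MSS}.
Note that two leaves lie in one class when they are connected through shared endpoints.
Leaves that cross in $P$ do not thereby meet in the pre-sphere.

\subsection{Tame planes}

We call $P$ \emph{tame} if it has no infinite product region and every set of pairwise non-separated leaves is finite.
For the rest of this section we assume that $P$ is tame.
Limits of closed subsets of $\cl{P}$ are Hausdorff limits.
Every statement has a counterpart with the foliations exchanged.

\begin{lemma}
\label{Lem:Limit}
Suppose that $\sigma_n$ are compact connected subsets of closed vertical leaves, converging to $\Lambda$.
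Then either $\Lambda$ is a point of $S^1(P)$, or it is contained in the closures of the finitely many vertical leaves that meet it.
In either case $\Lambda$, drawn in the upper hemisphere, lies in one class.
\end{lemma}

\begin{proof}
The vertical leaves meeting $\Lambda$ are pairwise non-separated, so finite in number.
Suppose that $\Lambda$ is not a point and that $z \in \Lambda$ lies in none of their closures.
Then near $z$ the set $\Lambda$ is contained in the circle.
So, along a subsequence, segments of the $\sigma_n$ converge to a non-degenerate arc of the circle.
Choose two rays, in regular leaves not containing any $\sigma_n$, that end at distinct interior points of this arc.
For large $n$ the segments cross both rays.
Thus the rays are horizontal, and the region between them is exhausted by rectangles.
This gives an infinite product region, a contradiction.
The last statement holds because $\Lambda$ is connected.
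\end{proof}

The rays ending at a given point of $S^1(P)$ are linearly ordered.
Two rays making a perfect fit have no ray between them.
By Theorem~\ref{Thm:Disc} they share an endpoint, and they are consecutive there.
In particular, a ray makes at most one perfect fit on each side.

\begin{lemma}
\label{Lem:Shared}
Suppose that $r$ and $r'$ are distinct rays with a common endpoint $z$.
Then their leaves are disjoint.
Furthermore, there is a finite sequence of rays from $r$ to $r'$ in which consecutive rays make perfect fits.
\end{lemma}

\begin{proof}
We may assume that $r$ is vertical.
Suppose that the two leaves are equal or cross.
Then their union contains a line bounding a half-plane whose only ideal point is $z$.
Uncountably many horizontal leaves enter this half-plane across $r$ and cannot leave.
They all end at $z$, a contradiction.

Now join $r$ to $r'$ by a compact arc $\beta$, avoiding singular points, so as to cut off a half-plane $W$ whose only ideal point is $z$.
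Choose points tending to $z$ along $r$ whose horizontal leaves are regular and do not end at $z$.
Follow these leaves into $W$ until they first return to $\bdy W$.
This gives segments $h_n$, which we may assume converge to a set $\Lambda$.

If $\Lambda = \{z\}$ then the $h_n$ eventually end on $r'$, and we obtain an infinite product region.
So $\Lambda$ meets $P$.
At any point of $\Lambda \cap P$, other than the limit of the terminal points of the $h_n$, the set $\Lambda$ continues in two directions along a leaf.
No leaf has two ends at $z$.
Thus $\Lambda$ is the closure of a single horizontal ray $r_1$.
Take a short vertical segment through a point far out on $r_1$.
The rectangles bounded by this segment, by $r$, and by the $h_n$ exhibit a perfect fit between $r$ and $r_1$.

If $r_1 \neq r'$ we repeat the argument, obtaining rays $r_2, r_3, \ldots$ between $r$ and $r'$.
Suppose that this never stops.
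By the first paragraph the leaves of the $r_i$ are pairwise disjoint, and each leaves $W$ across $\beta$.
The first points where they do so are monotone along $\beta$, so converge to a regular point.
Since these leaves are alternately vertical and horizontal, two of them cross, a contradiction.
\end{proof}

\begin{lemma}
\label{Lem:Closed}
Suppose that any two equivalent points of the pre-sphere are joined by a chain of at most $D$ closed leaves, for a constant $D$.
Then the equivalence relation is closed, and the quotient of the pre-sphere is $S^2(P)$.
\end{lemma}

\begin{proof}
Given a convergent sequence of equivalent pairs, pass to a subsequence so that the leaves of the chains converge.
By Lemma~\ref{Lem:Limit} each limit lies in one class, and consecutive limits meet.
So the relation is closed and the quotient is Hausdorff.
The natural map from the compact space $S^2(P)$ to this quotient is a continuous bijection, hence a homeomorphism.
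\end{proof}

\section{Orbit spaces}
\label{Sec:Orbit}

From here to the end of Section~\ref{Sec:Strings}, $N$ is a closed oriented hyperbolic three-manifold and $\varphi$ is a pseudo-Anosov flow on $N$.
Set $G = \pi_1(N)$.
The space $\calO$ of orbits in $\cover{N}$ is a bifoliated plane~\cite{FM}.
We take the unstable foliation to be vertical.
The group $G$ acts cocompactly on $\calO$, preserving the orientation.
A point or leaf is \emph{periodic} if its stabiliser is non-trivial.
Singular points are periodic, and there are only countably many periodic leaves.

\subsection{Lozenges}

\begin{definition}
A \emph{lozenge} is a rectangle $L$ whose parametrisation extends to a proper embedding of $[0,1]^2$ minus two opposite corners.
We denote the image by $\cl{L}$.
It consists of $L$, two \emph{corners}, and four open \emph{sides}.
We require that the sides contain no singular points.
The lozenge is \emph{positive} if its corners are at the south-west and north-east, and \emph{negative} otherwise.
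\end{definition}

The leaves through a regular point cut $\calO$ into four open \emph{quadrants}.
We call the north-east and south-west quadrants \emph{positive}, and the others \emph{negative}.
Reversing the orientation of $\calO$ exchanges the two signs.

The sides of a lozenge are entire prongs.
This has a consequence that we use often.
\begin{equation}
\label{Eqn:Absorb}
\parbox{0.82\textwidth}{Suppose that a lozenge and a compact rectangle have a common corner and lie between the same two prongs there. Then the lozenge contains the opposite corner of the rectangle.}
\tag{$*$}
\end{equation}

We collect the standard structure theory.
See~\cite[Section~4]{Fen99} or~\cite{BM}.
The density statement uses Mosher's theorem~\cite{Mos} that $\varphi$ is transitive.

\begin{theorem}
\label{Thm:Facts}
\leavevmode
\begin{enumerate}
\item
\label{Itm:Periodic}
Point stabilisers are trivial or infinite cyclic.
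A non-trivial element preserving a leaf fixes a point of it, and this is the only periodic point of that leaf.
If it preserves the prongs there, then it expands one of the two leaves through the point and contracts the other.
\item
\label{Itm:Chain}
Two points fixed by a common non-trivial element are joined by a finite chain of lozenges with periodic corners.
\item
\label{Itm:NonSep}
Non-separated leaves are periodic and fall into finitely many $G$--orbits.
The periodic points of two non-separated leaves are joined by a chain of at least two lozenges, with consecutive lozenges sharing a side.
\item
\label{Itm:Tame}
The plane $\calO$ is tame, and the $G$--orbit of every leaf is dense. \qed
\end{enumerate}
\end{theorem}

The \emph{lozenge graph} has the periodic points as its vertices and the lozenges between them as its edges.
It is locally finite.
By~\eqref{Itm:Chain}, freely homotopic closed orbits have lifts in a common component.

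\begin{lemma}
\label{Lem:Component}
Suppose that $C$ is a component of the lozenge graph.
\begin{enumerate}
\item
Some non-trivial $g \in G$ fixes all vertices of $C$ and all of their prongs.
\item
If a leaf contains a vertex of $C$, then so does every leaf in its class.
\item
Each $G$--orbit contains only finitely many vertices of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g$ fixing one vertex and its prongs.
It preserves each lozenge at that vertex, so also the opposite corner and its prongs.
This gives (1).
If $g$ preserves a ray then, by Lemma~\ref{Lem:Shared}, it preserves all rays with the same endpoint.
It therefore fixes a point on each of their leaves, together with all prongs there.
Now (2) follows from Theorem~\ref{Thm:Facts}\eqref{Itm:Chain}.

Suppose that $x$ and $hx$ are vertices of $C$.
Then $g$ and $hgh^{-1}$ lie in the cyclic stabiliser of $hx$.
So $h$ preserves the axis of $g$ in $\HH^3$.
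The stabiliser of this axis contains $\langle g \rangle$ with finite index, giving (3).
\end{proof}

\subsection{Bounded flows}

Here is what we need from~\cite[Main Theorem and Theorems~C, E, F, and~G]{Fen16}.
For the last item see also~\cite[Section~3]{FLT}.

\begin{theorem}[Fenley]
\label{Thm:Fenley}
Suppose that there is a uniform bound on the number of closed orbits of $\varphi$ in a free homotopy class.
\begin{enumerate}
\item
The flow $\varphi$ is quasigeodesic.
\item
\label{Itm:FitChains}
There is a bound on the length of any sequence of distinct leaves in which consecutive leaves make perfect fits.
\item
\label{Itm:Uniform}
The space $S^2(\calO)$ is a two-sphere.
The group $G$ acts on it as a convergence group, and all points are conical limit points.
\item
\label{Itm:Endpoints}
Assign to each vertical leaf the common backward endpoint in $\bdy\HH^3$ of its orbits, and to each horizontal leaf the common forward endpoint.
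Then leaves in the same class are assigned the same point. \qed
\end{enumerate}
\end{theorem}

\section{Limits of rectangles}
\label{Sec:Rectangles}

Here we show that lozenges cannot lose their corners in a limit.
This is closely related to Fenley's bound on the thickness of lozenges~\cite{Fen16}.
We give a direct argument in the plane.

Suppose that $R \subset \calO$ is a rectangle.
Its north-east corner is \emph{material} if some sequence in $R$, with coordinates tending to $(1,1)$, converges to a point $q \in \calO$.
In this case infinitely many terms lie in one sector of a polygon about $q$.
It follows that, near this corner, $R$ is the interior of a compact rectangle with a corner at $q$.
Otherwise the corner is \emph{ideal}.

The regular horizontal leaves crossing $R$ are nested.
As they move north their closures converge.
We call the horizontal leaves meeting the limit the \emph{north leaves} of $R$.
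We use similar terms for the other directions.

\begin{lemma}
\label{Lem:Sides}
Suppose that $R$ is a rectangle.
\begin{enumerate}
\item
\label{Itm:Precompact}
If a vertical cross-section has no north endpoint in $\calO$, then it lies in a periodic leaf, and $R$ has at least two north leaves.
\item
\label{Itm:IdealCorner}
The north leaves lie in one class.
If the north-east corner is ideal, then this class also contains the east leaves.
\item
\label{Itm:Interval}
The north endpoints of vertical cross-sections that lie in a given leaf form an open interval in that leaf.
Any endpoint of this interval in $\calO$ is a material corner of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the limit defining the north leaves.
Suppose that a cross-section, in the leaf $\ell$, contains a northward ray $r$.
The horizontal leaves of $R$ meet $\ell$ in points that escape along $r$.
So $\Lambda$ misses $\ell$ and contains the endpoint of $r$.
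There are no infinite product regions, so $\Lambda$ contains points of $\calO$ on both sides of $r$.
As $\Lambda$ meets each horizontal leaf in a connected set, these points lie in distinct north leaves.
Those leaves are non-separated, hence periodic.
By Lemma~\ref{Lem:Limit} their class contains $\ell$, so $\ell$ is periodic by Lemma~\ref{Lem:Component}.
This gives~\eqref{Itm:Precompact}.

At an ideal corner the two adjacent limits share a point of the circle.
So~\eqref{Itm:IdealCorner} follows from Lemma~\ref{Lem:Limit}.

If two cross-sections end on a leaf $h$, then they bound a product, and so those between them also end on $h$.
Looking in a polygon shows that the resulting interval in $h$ is open.
Suppose that it has an endpoint $q$.
The nearby cross-sections accumulate on a vertical prong at $q$.
This prong is not part of a cross-section, since that cross-section would end at $q$.
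So the nearby cross-sections exit the east or west of $R$, and $q$ is a material corner.
\end{proof}

Suppose that rectangles $R_n$ all contain a common rectangle.
Choose a point $o$ in it whose leaves are not periodic.
Write $R_n = I_n \times J_n$ with $I_n \subset H(o)$ and $J_n \subset V(o)$.
Along a subsequence these intervals converge to open intervals $I$ and $J$.
Then $R = I \times J$ is a rectangle, and each of its compact subsets lies in $R_n$ for large $n$.
We say that the $R_n$ \emph{converge} to $R$.
By Lemma~\ref{Lem:Sides}\eqref{Itm:Precompact}, both $I$ and $J$ are precompact.

\begin{lemma}
\label{Lem:Corners}
Suppose that the $R_n$ converge to $R$, and that $q$ is a material corner of $R$.
Then for large $n$ the corresponding corners of the $R_n$ are material, and they converge to $q$.
\end{lemma}

\begin{proof}
Say that $q$ is the north-east corner.
Let $U$ be any polygon about $q$.
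Choose $z \in R$ so that the part of $R$ north-east of $z$ has closure in the interior of $U$.
Take $n$ large, so that $z \in R_n$.
Let $\alpha_n$ be the part of the horizontal cross-section of $R_n$ running east from $z$.
Let $s$ and $s_n$ be the east endpoints of $I$ and $I_n$.

If $s_n \leq s$ then $\alpha_n$ lies in $U$.
If $s_n > s$ for some $n$, then that $R_n$ contains a compact vertical segment from $s$ to $H(z)$, ending in the interior of $U$.
Holonomy along this segment is continuous, and $s_n \to s$.
So in all cases $\alpha_n \subset U$ for large $n$.
The same holds for the segment running north from $z$.
By convexity, the part of $R_n$ north-east of $z$ lies in $U$.
\end{proof}

\begin{lemma}
\label{Lem:Thick}
Suppose that rectangles $R_n$ have material corners $x_n$ converging to $x$.
Suppose that the two boundary segments of $R_n$ at $x_n$ leave a fixed polygon about $x$ without meeting a singular point.
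Then infinitely many of the $R_n$ contain a common rectangle.
\end{lemma}

\begin{proof}
Cut the two segments where they leave the polygon.
They span a subrectangle of $R_n$.
Its fourth corner lies on two of the leaves bounding the polygon, so by convexity is a vertex of the polygon.
Along a subsequence this vertex is constant.
The subrectangles then eventually contain any compact subset of the interior of the sector at that vertex.
\end{proof}

\begin{proposition}
\label{Prop:Three}
No rectangle in $\calO$ has three ideal corners.
\end{proposition}

\begin{proof}
Suppose that the north-west, north-east, and south-east corners of $R$ are ideal.
By Lemma~\ref{Lem:Sides}\eqref{Itm:IdealCorner}, the leaves on all four sides of $R$ lie in one class.

We first show that none of these leaves is periodic.
Otherwise, by Lemma~\ref{Lem:Component}, some $g \neq 1$ fixes a point in each of them.
By Lemma~\ref{Lem:Sides}\eqref{Itm:Interval}, the endpoints of vertical cross-sections fill an entire line in some north leaf.
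This line contains the fixed point $u$ of that leaf.
Similarly, some horizontal cross-section ends at the fixed point $w$ of an east leaf.
Then $V(u) \cap H(w)$ is a point of $R$ fixed by $g$.
This is a second periodic point of $V(u)$, a contradiction.

Thus $R$ has a single regular leaf on each side.
Let $h$ and $k$ be the north and south leaves.
Every point of $h$ is the endpoint of a cross-section running to $k$.
Let $\sigma$ be the closure of one of these, with endpoint $q \in h$.
Following the orbit $q$ forwards, we find $g_n \in G$ so that $g_n q$ converges to a point $y$, while no compact set contains infinitely many of the unstable segments $g_n\sigma$.

By Lemma~\ref{Lem:Thick}, applied to one half of $g_nR$, we may assume that the $g_nR$ converge to a rectangle $R'$.
By Lemma~\ref{Lem:Corners}, the same three corners of $R'$ are ideal.
So $R'$ also has single, non-periodic, north and south leaves $h'$ and $k'$.
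These are limits of $g_nh$ and $g_nk$.
As $h'$ is separated from all other leaves, it contains $y$.
Thus a compact vertical segment without singular points runs from $y$ to $k'$.
The segments $g_n\sigma$, which run from $g_nq$ to $g_nk$, converge to it.
This is a contradiction.
\end{proof}

\section{Isolated quadrants are periodic}
\label{Sec:Finite}

We say that two points of $\calO$ \emph{cross} if they are the south-west and north-east corners of a compact rectangle.
The name comes from geodesic flows on surfaces: there, for one of the two orientations, nearby points cross exactly when their geodesics do.
The next result is modelled on the following fact.
A boundary leaf of a geodesic lamination is closed, unless it is asymptotic to another leaf on its free side.

\begin{proposition}
\label{Prop:Finite}
Suppose that $\calQ$ is a $G$--invariant set of negative quadrants.
Let $Y$ be the set of their corners and let $\cl{Y}$ be its closure in $\calO$.
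Suppose the following.
\begin{itemize}
\item[(a)]
The set $\cl{Y}$ contains no singular point.
\item[(b)]
No two points of $Y$ cross.
\item[(c)]
If $Q \in \calQ$ has corner $x$, then $\bdy Q \cap \cl{Y} = \{x\}$, and $x$ is not a limit of points of $Y \cap Q$.
\end{itemize}
Then $Y$ is a finite union of $G$--orbits of periodic points.
\end{proposition}

\begin{proof}
The statement is invariant under orbit equivalence.
So we may assume that $\varphi$ is smooth and hyperbolic away from its singular orbits~\cite[Section~5]{AT}.
By (a), the orbits in $\cl{Y}$ project to a compact hyperbolic set $K \subset N$.
Fix a small radius.
For a point $\xi \in \cover{N}$ above $K$, project to $\calO$ the strong stable and strong unstable segments of this radius about $\xi$.
They span a compact rectangle $B(\xi)$ without singular points.
It depends continuously and equivariantly on $\xi$.

Suppose that $Q \in \calQ$ has corner $x$, and that $\xi$ lies on the orbit $x$.
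Call the pair $(\xi,Q)$ \emph{thick} if the open rectangle $Q \cap \operatorname{int} B(\xi)$ misses $Y$.

\begin{claim}
\label{Clm:Thick}
There are arbitrarily large $t$ so that $(\varphi_t(\xi),Q)$ is thick.
\end{claim}

\begin{proof}
Draw $Q$ as the south-east quadrant at $x$.
Set $B_t = Q \cap \operatorname{int} B(\varphi_t(\xi))$.
We measure the \emph{depth} of a point of $B_t$ by projecting it horizontally to the south prong at $x$.
The depth of the south side of $B_t$ is continuous in $t$ and tends to zero.

Suppose that $B_{t_0}$ meets $Y$.
Let $d$ be the infimum of the depths of the points of $Y \cap B_{t_0}$.
By (c) we have $d > 0$.
Choose $t_1 > t_0$ so that the south side of $B_{t_1}$ has depth $d$.
Suppose that $y'$ lies in $Y \cap B_{t_1}$.
Its depth is less than $d$, so it does not lie in $B_{t_0}$.
Hence it is strictly east, as well as strictly north, of every point of $Y \cap B_{t_0}$.
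Choose such a point $y$ with depth close to $d$.
Then $y$ and $y'$ both lie in a rectangle slightly taller than $B_{t_1}$.
So they cross, contrary to (b).
Thus $B_{t_1}$ misses $Y$.
\end{proof}

Now suppose that $(\xi,Q)$ and $(\xi',Q')$ are thick, that $\xi$ is very close to $\xi'$, and that both quadrants point south-east.
Let $x$ and $x'$ be the corners.
By (b), neither is north-east of the other.
By thickness, neither is south-east of the other.
By (c), neither is due east or due south of the other.
So $x = x'$.

The space of points of $K$, equipped with one of their two negative quadrants, is compact.
We deduce that the thick pairs project into finitely many compact orbit segments in $N$.
By Claim~\ref{Clm:Thick}, each orbit coming from $Y$ visits one of these segments at arbitrarily large times.
So these orbits are closed, and there are finitely many of them.
\end{proof}

\section{Strings of lozenges are bounded}
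\label{Sec:Strings}

This section proves our result on closed manifolds.

\begin{theorem}
\label{Thm:Bounded}
Suppose that $\varphi$ is a pseudo-Anosov flow on a closed hyperbolic three-manifold, and is not an $\RR$--covered Anosov flow.
Then there is a uniform bound on the number of closed orbits in a free homotopy class.
Hence $\varphi$ is quasigeodesic.
\end{theorem}

By Theorem~\ref{Thm:Fenley} it suffices to bound the components of the lozenge graph.
That graph is unchanged by passing to a finite cover, so we keep the assumption that $N$ is oriented.

\subsection{Overlapping lozenges}

The following is well known for points in the interior of a lozenge; see~\cite{BM}.

\begin{lemma}
\label{Lem:Overlap}
Suppose that $L$ is a positive lozenge with south-west corner $x$ and north-east corner $y$.
Suppose that $q$ lies in $\cl{L} - \{x,y\}$.
\begin{enumerate}
\item
\label{Itm:NoNegative}
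If $q \in L$, then $q$ is not a corner of a negative lozenge.
\item
\label{Itm:Swap}
Suppose that $q$ is the south-west corner of a lozenge $L'$.
If $q \in L$ then $y \in L'$.
If $q$ lies in the south, north, west, or east side of $L$, then $y$ lies in the east, south, north, or west side of $L'$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $q \in L$.
In a lozenge to the north-west of $q$ the leaves $V(x)$ and $H(y)$ would meet.
But they make a perfect fit.
The south-east is similar, giving~\eqref{Itm:NoNegative}.
The first statement of~\eqref{Itm:Swap} is~\eqref{Eqn:Absorb}.

If $q$ is in the north or east side of $L$, then $y$ lies on the east or north prong at $q$, as required.
Suppose that $q$ is in the south side.
The east sides of $L$ and $L'$ make a perfect fit with the same ray, on the same side, so both lie in $V(y)$.
The leaf $H(y)$ meets the west side of $L'$, and so also its east side.
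It does so at $y$.
The remaining case is symmetric.
\end{proof}

A \emph{string} is a sequence of regular points $x_i$, indexed by an interval of integers, with positive lozenges $L_i$ having corners $x_i$ and $x_{i+1}$.
We require $L_{i-1} \neq L_i$.
We always draw $x_{i+1}$ to the north-east of $x_i$, and we write $V_i = V(x_i)$ and $H_i = H(x_i)$.

\subsection{Special points}

A periodic point is \emph{special} if it is singular, or is a corner of lozenges of both signs.
By Lemma~\ref{Lem:Overlap}\eqref{Itm:NoNegative} and its mirror image, no lozenge contains a special point in its interior.

At a regular special point two lozenges share a side.
The two leaves making perfect fits with that side are non-separated.
So, by Theorem~\ref{Thm:Facts}\eqref{Itm:NonSep}, there are finitely many $G$--orbits of special points.
By the same item, special points exist unless $\varphi$ is an $\RR$--covered Anosov flow.

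\begin{proposition}
\label{Prop:Special}
A component of the lozenge graph containing a special point is finite.
\end{proposition}

\begin{proof}
Suppose that $C$ is an infinite such component.
By Lemma~\ref{Lem:Component}(3) it has finitely many special vertices.
So it contains an embedded path $x_0, x_1, x_2, \ldots$ where only $x_0$ is special.
The lozenges $L_i$ of this path all have the same sign, say positive.
Let $Y$ be the union of the $G$--orbits of the $x_i$, for $i \geq 1$.
Let $\calQ$ be the set of all negative quadrants at points of $Y$.
We check the hypotheses of Proposition~\ref{Prop:Finite}.

Suppose that $hx_j \in L_i$, where $h \in G$ and $j \geq 1$.
By Lemma~\ref{Lem:Overlap}\eqref{Itm:Swap}, the lozenge $hL_{j-1}$ contains a corner $x_k$ of $L_i$.
So $x_k$ is not special, and $k \geq 1$.
By the same lemma the two lozenges $L_{k-1}$ and $L_k$ contain, between them, both corners of $hL_{j-1}$.
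Thus $hx_{j-1}$ also lies in a lozenge of the path.
By induction so does $hx_0$, which is impossible.
With~\eqref{Eqn:Absorb}, this proves (b).

Suppose that $p$ is singular or lies in $Y$.
Choose $g \neq 1$ fixing $p$ and its prongs.
Suppose that $y \in Y - \{p\}$ is very close to $p$.
Since $y$ is periodic, it does not lie on a leaf through $p$.
If $y$ and $p$ cross, then $p$ lies in a lozenge at $y$.
This is impossible if $p$ is singular, and contradicts (b) otherwise.
So we may draw $y$ to the south-east of $p$, in some sector.
As $g$ expands one coordinate and contracts the other, $y$ and $gy$ cross.
This again contradicts (b).

Thus $p$ is not a limit of points of $Y - \{p\}$, which gives (a).
Also, no point of $\cl{Y} - \{p\}$ lies on a leaf through $p$, since powers of $g$ would carry it towards $p$.
This gives (c).
So the $x_i$ lie in finitely many $G$--orbits, contradicting Lemma~\ref{Lem:Component}(3).
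\end{proof}

With Lemma~\ref{Lem:Component}(2) and Theorem~\ref{Thm:Facts}\eqref{Itm:NonSep} we obtain the following.

\begin{corollary}
\label{Cor:Ordinary}
Suppose that a class has infinitely many leaves.
Then each of them is regular, is separated from all other leaves, and contains no special point. \qed
\end{corollary}

In particular this applies to the leaves $V_i$ and $H_i$ of any bi-infinite string.

\subsection{Limits of strings}

\begin{lemma}
\label{Lem:Strings}
Suppose that $(x^n_i)_{|i| \leq n}$ are strings, with lozenges $L^n_i$.
Suppose that the $x_0^n$ converge, or that the $L_0^n$ contain a common rectangle.
Then there is a bi-infinite string $(x_i)$ so that, along a subsequence, $x_i^n \to x_i$ and $L_i^n \to L_i$ for every $i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Thick}, in either case we may assume that the $L_0^n$ converge to a rectangle $L_0$.
By Lemma~\ref{Lem:Corners} its north-west and south-east corners are ideal.
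By Proposition~\ref{Prop:Three} its other corners, $x_0$ and $x_1$, are material.
By Lemma~\ref{Lem:Corners} again, they are the limits of $x_0^n$ and $x_1^n$.
We now repeat the argument with $L^n_{\pm1}$, and so on.
A diagonal subsequence gives rectangles $L_i$ with corners $x_i$ and $x_{i+1}$, for all $i$.
Consecutive rectangles are disjoint.

Fix $i < j$.
Any regular vertical leaf meeting $L_i$ separates $x_i^n$ from $x_j^n$, for large $n$.
So $V(x_i) \neq V(x_j)$.
By Lemma~\ref{Lem:Sides}\eqref{Itm:IdealCorner}, the leaf $V(x_i)$ is in the same class as $H(x_{i \pm 1})$.
Thus each of the leaves $V(x_i)$ and $H(x_i)$ lies in a class with infinitely many leaves.
By Corollary~\ref{Cor:Ordinary}, each $L_i$ has a single regular leaf on each side.
By Lemma~\ref{Lem:Sides}\eqref{Itm:Precompact} and~\eqref{Itm:Interval}, it is a lozenge.
\end{proof}

Let $X \subset \calO$ be the set of all corners of bi-infinite strings.
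We call the lozenges of such strings \emph{long}.
The set $X$ is $G$--invariant.
A point of $X$ determines its string, up to reindexing.
So Lemma~\ref{Lem:Strings} shows that $X$ is closed, and that the string depends continuously on the point.

\subsection{Splicing}

Suppose that $(x_i)$ is a bi-infinite string.
For even $i$, let $L_i^*$ be the union of $L_i$ with its two horizontal sides.
For odd $i$, let $L_i^*$ be the union of $L_i$ with its two vertical sides.

\begin{lemma}
\label{Lem:Splice}
If $X$ meets one of the sets $L_i^*$, then it meets all of them.
Furthermore, if $q \in X \cap L_0^*$ then the point $V(q) \cap H_0$ lies in $X$.
\end{lemma}

\begin{proof}
Suppose that $x_i' \in X \cap L_i^*$.
Index its string so that $L_i'$ is to the north-east of $x_i'$.
Apply Lemma~\ref{Lem:Overlap}\eqref{Itm:Swap} to $L_i$ and $L_i'$, and then to $L_i'$ and $L_{i+1}$.
If $x_i' \in L_i$ we find that $x'_{i+1} \in L_{i+1}$.
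If $x_i'$ is in the south, north, west, or east side of $L_i$, we find that $x'_{i+1}$ is in the west, east, south, or north side of $L_{i+1}$, respectively.
Thus $x'_{i+1} \in L^*_{i+1}$.
After a half-turn the same argument gives $x'_{i-1} \in L^*_{i-1}$.
So $x_j' \in L_j^*$ for every $j$.

We may therefore define $x_j'' = V'_j \cap H_j$ for even $j$, and $x_j'' = V_j \cap H'_j$ for odd $j$.
Suppose that $j$ is even.
Consider the part of $\cl{L}_j$ east of $V_j'$ and the part of $\cl{L'_j}$ west of $V_{j+1}$.
Both are products running from $V_j'$ to $V_{j+1}$, and they overlap or abut.
The first lacks its south-east corner and the second lacks its north-west corner.
Their union is the closure of a positive lozenge with corners $x_j''$ and $x_{j+1}''$.
For odd $j$ we exchange the foliations.
Thus $(x_j'')$ is a bi-infinite string.
Taking $x_0' = q$ completes the proof.
\end{proof}

\subsection{An outermost string}

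\begin{lemma}
\label{Lem:Outermost}
Suppose that $X$ is not empty and that $p$ is a special point.
Then some vertical prong $\rho$ at $p$ meets a long lozenge.
Among the intervals $L \cap \rho$, with $L$ long, there is one that is maximal under inclusion.
\end{lemma}

\begin{proof}
The orbit of $V(p)$ is dense, so some vertical prong $\rho$ meets a long lozenge, in an interval $J$.
Draw $\rho$ running north from $p$.
By Corollary~\ref{Cor:Ordinary}, no point of $X$ lies on a leaf through $p$.
Hence any long lozenge meeting $\rho$ does so in a cross-section whose closure is compact and misses $p$.

Parametrise $\rho$ by $[0,\infty)$.
Among the long lozenges containing $J$, choose a sequence $L^n$ so that the lengths of $L^n \cap \rho$ tend to their supremum.
Let $x^n$ be the south-west corner of $L^n$.
Fix $o \in J$.

Suppose that, along a subsequence, the points $V(x^n) \cap H(o)$ tend to $o$.
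Take a thin compact rectangle with east side $[p,o]$.
For large $n$, both leaves through $x^n$ cross this rectangle.
So the $x^n$ lie in it and accumulate on $[p,o]$.
This is impossible, as $X$ is closed.

Therefore the $L^n$ contain a fixed segment running west from $o$.
They also contain $J$, so they contain a common rectangle.
By Lemma~\ref{Lem:Strings} a subsequence converges, together with its corners, to a long lozenge $L$.
No side of $L$ lies in $V(p)$.
Hence $L$ contains $J$, and $L \cap \rho$ realises the supremum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Bounded}]
Suppose that the lozenge graph has arbitrarily large components.
By Proposition~\ref{Prop:Special}, those containing special points have bounded size.
Any other component is a path of lozenges of a single sign.
Reversing the orientation of $\calO$ if necessary, we obtain arbitrarily long strings.
We translate their midpoints into a compact set and apply Lemma~\ref{Lem:Strings}.
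So $X$ is not empty.

By hypothesis there is a special point.
Let $\rho$ be given by Lemma~\ref{Lem:Outermost}, and let $(x_i)$ be a bi-infinite string so that $L_0 \cap \rho$ is maximal.

\begin{claim}
\label{Clm:Empty}
The set $X$ misses $L_i^*$, for every $i$.
\end{claim}

\begin{proof}
Otherwise, by Lemma~\ref{Lem:Splice}, there is a point $q \in X \cap L_0^*$.
It does not lie on $\rho$.
After a half-turn, replacing $x_i$ by $x_{1-i}$, we may assume that it is west of $\rho$.
By Lemma~\ref{Lem:Splice} the point $V(q) \cap H_0$ is the south-west corner of a long lozenge $L'$.
The south side of $L'$ contains $\rho \cap H_0$, and its west side crosses $H_1$.
So $L' \cap \rho$ properly contains $L_0 \cap \rho$, a contradiction.
\end{proof}

Let $Q_i$ be the south-east quadrant at $x_i$ when $i$ is even, and the north-west quadrant when $i$ is odd.

\begin{claim}
\label{Clm:Isolated}
For every $i$, the point $x_i$ is not a limit of points of $X \cap Q_i$.
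\end{claim}

\begin{proof}
Suppose that $x_i' \in X$ is close to $x_i$ and south-east of it.
Then $V_i'$ passes through $L_i$, so crosses $H_{i+1}$.
Thus both $H_i$ and $H_{i+1}$ pass through $L_i'$.
In particular $H_i$ crosses $V'_{i+1}$, and so $V'_{i+1}$ passes through $L_i$.
We deduce that $x'_{i+1}$ is north-west of $x_{i+1}$.
By symmetry, the same holds with south-east and north-west exchanged, and with $i-1$ in place of $i+1$.

Strings vary continuously.
So if the claim fails for one index then it fails for $i = 0$.
But for $x_0' \in X \cap Q_0$ close to $x_0$, the lozenge $L_0'$ meets $\rho$, and both $H_0$ and $H_1$ pass through it.
This contradicts the maximality of $L_0 \cap \rho$.
\end{proof}

We apply Proposition~\ref{Prop:Finite} to the $G$--translates of the $Q_i$.
Here $\cl{Y} \subset X$, giving (a).
Claim~\ref{Clm:Empty} and~\eqref{Eqn:Absorb} give (b).
The two open prongs bounding $Q_i$ lie in $L_{i-1}^*$ and $L_i^*$.
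So the two claims give (c).

Thus the $x_i$ are periodic and lie in finitely many $G$--orbits.
However, they are infinitely many vertices of one component of the lozenge graph.
This contradicts Lemma~\ref{Lem:Component}(3).
\end{proof}

\section{The flow two-sphere}
\label{Sec:Sphere}

Let $\varphi$, $N$, $\kappa$, and $M$ be as in Theorem~\ref{Thm:Main}.
Set $\Gamma = \pi_1(M)$.
Let $\calL$ be the space of orbits in $\cover{M}$; we see below that it is a bifoliated plane.
We define $S^2(\varphi,\kappa) = S^2(\calL)$.
Neither space changes when we pass to a finite cover of $M$.
Until Section~\ref{Sec:Proof} we assume that $\kappa$ is not empty.

\subsection{A branched cover}

\begin{lemma}
\label{Lem:Cover}
After replacing $M$ by a finite cover, we may assume the following.
The manifold $N$ is oriented and hyperbolic.
The components of $\kappa$ are disjoint simple closed geodesics, and each is a singular orbit with at least three prongs.
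\end{lemma}

\begin{proof}
Pass to an oriented cover.
Consider the orbifold with underlying space $N$ and with cone angle $2\pi/m$ along $\kappa$.
For large $m$ it is hyperbolic, by Thurston's Dehn filling theorem~\cite[Section~5.8]{Thu}.
By Selberg's lemma it has a finite cover which is a manifold.
The flow lifts to a pseudo-Anosov flow there, and the number of prongs along $\kappa$ is multiplied by $m$.
\end{proof}

We make these assumptions from now on.
Since $\varphi$ has a singular orbit, Theorems~\ref{Thm:Bounded} and~\ref{Thm:Fenley} apply.
Let $\calK \subset \calO$ be the closed discrete set of lifts of $\kappa$.
The map $\cover{N} \to \calO$ is a line bundle.
So $\calL$ is the universal cover of $\calO - \calK$, and is a bifoliated plane.
Let $\pi \colon \calL \to \calO - \calK$ be the covering map.

We regard a class as a graph, whose vertices are its singular points and its points on the circle.

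\begin{lemma}
\label{Lem:ClosedClasses}
The classes of $\calO$ are trees with a uniformly bounded number of edges.
Each has at most one vertex coming from $\calK$.
\end{lemma}

\begin{proof}
A leaf makes boundedly many perfect fits.
So the bound follows from Lemma~\ref{Lem:Shared} and Theorem~\ref{Thm:Fenley}\eqref{Itm:FitChains}.
By Lemma~\ref{Lem:Closed} and Theorem~\ref{Thm:Fenley}\eqref{Itm:Uniform}, the quotient of the pre-sphere is a sphere.
The quotient map has connected fibres, so the complement of each fibre is connected.
Thus no class contains a Jordan curve.

The lifts of $\kappa$ are distinct axes for the discrete group $G$.
So all of their endpoints are distinct.
The last statement now follows from Theorem~\ref{Thm:Fenley}\eqref{Itm:Endpoints}.
\end{proof}

\begin{lemma}
The plane $\calL$ is tame.
\end{lemma}

\begin{proof}
The map $\pi$ is injective on leaves, and hence on rectangles.
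A ray of $\calL$ projects either to a ray of $\calO$ or to a segment ending in $\calK$.
The latter happens only countably often.
So an infinite product region would give a rectangle in $\calO$ with uncountably many cross-sections containing rays.
This contradicts Lemma~\ref{Lem:Sides}\eqref{Itm:Precompact}.

A set of pairwise non-separated leaves projects to a finite set of leaves of $\calO - \calK$.
Suppose that two of them have the same image.
Then a nearby leaf passes close to two different lifts of one point.
(Use the singular point, if there is one.)
Its image meets a small polygon about that point in a disconnected set, which is impossible.
\end{proof}

\subsection{Classes}

Take a small polygon about a point of $\calK$ and delete its centre.
Each component of its preimage in $\calL$ is a bi-infinite fan of sectors.
The lifted prongs give a bi-infinite sequence of rays, in which consecutive rays make perfect fits.
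These have a common endpoint $c$.
By Lemma~\ref{Lem:Shared} no other ray ends there.
We call $c$ a \emph{cusp}.
Thus the set $\Delta \subset S^1(\calL)$ of cusps is in equivariant bijection with the set of cusps of $\cover{M}$.
The stabiliser $\Gamma_c \cong \ZZ^2$ is the corresponding cusp subgroup.

\begin{proposition}
\label{Prop:Classes}
There is a constant $D$ with the following properties.
A class of $\calL$ containing no cusp is a tree with at most $D$ edges.
A class containing a cusp $c$ contains no other cusp.
It is a union of trees $(T_k)_{k \in \ZZ}$, each with at most $D$ edges, that meet only at $c$ and converge to $c$ as $|k| \to \infty$.
\end{proposition}

\begin{proof}
Delete the cusps from a class, keeping their incident edges, which become half-open.
Let $C$ be a component of the resulting graph.
Rays not ending at cusps project to rays of $\calO$, and perfect fits between them project to perfect fits.
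So, by Lemma~\ref{Lem:Shared}, the map $\pi$ induces a locally injective map from $C$ to a class $T$ of $\calO$.
Since $T$ is a tree, this map is injective.
Thus $C$ is a tree with boundedly many edges.

The image of $C$ misses $\calK$, and each half-open edge maps onto a prong at a vertex coming from $\calK$.
The tree $T$ has at most one such vertex, and this vertex separates its prongs from one another.
So $C$ has at most one half-open edge.
This proves everything except the convergence; here $T_k$ is the tree containing the $k$th ray at $c$.

The meridian $\mu \in \Gamma_c$ is a deck transformation of $\pi$, and it shifts the index $k$.
Suppose that $\ell$ is a leaf.
The leaves $\mu^j\ell$ are distinct and have the same projection, so a small polygon in $\calL$ meets at most one of them.
By Lemma~\ref{Lem:Limit} their diameters in $\cl{\calL}$ tend to zero.
Hence so do the diameters of the $T_k$.
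\end{proof}

\begin{theorem}
\label{Thm:Sphere}
The space $S^2(\calL)$ is a two-sphere, and $\Delta$ injects into it.
\end{theorem}

\begin{proof}
By Proposition~\ref{Prop:Classes} and Lemma~\ref{Lem:Closed}, the relation on the pre-sphere is closed.
Every class is a point or a dendrite, so it is connected and has connected non-empty complement.
Moore's theorem~\cite{Moo} states that the quotient of a two-sphere by such a relation is a two-sphere.
No class contains two cusps, so $\Delta$ injects.
\end{proof}

\section{Convergence action}
\label{Sec:Convergence}

A sequence $(g_n)$ of homeomorphisms of a sphere $Z$ \emph{collapses}, with \emph{attractor} $a$ and \emph{repeller} $b$, if it converges to the constant $a$ locally uniformly on $Z - \{b\}$.
In this case $(g_n^{-1})$ collapses with the roles of $a$ and $b$ exchanged.
An action is a \emph{convergence action} if every sequence of distinct group elements has a collapsing subsequence.

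\begin{proposition}
\label{Prop:Convergence}
The action of $\Gamma$ on $S^2(\calL)$ is a convergence action.
\end{proposition}

For a class $A$, let $|A| \subset \cl{\calL}$ be the closed set obtained by folding the two hemispheres together.
Note that $A$ and $|A|$ meet the circle in the same set.

\begin{lemma}
\label{Lem:Attractor}
Suppose that $(g_n)$ is a sequence of distinct elements of $\Gamma$.
After passing to a subsequence, there is a class $A$ as follows.
For every compact $F \subset \calL$, the sets $g_nF$ accumulate only on $|A|$.
\end{lemma}

\begin{proof}
Suppose that $R$ is a compact rectangle and that $g_nR$ converges to $\Lambda$.
We show that $\Lambda$ meets the circle and lies in $|A_R|$ for some class $A_R$.

Any two points of $g_nR$ are joined by two leaf segments in $g_nR$.
So if $\Lambda$ lies in the circle then it is a point, by Lemma~\ref{Lem:Limit}.
Otherwise we may choose $x_n \in R$ so that $g_nx_n$ converges to a point $y \in \calL$.
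The deck group of $\pi$ acts properly discontinuously.
So we may assume that the $g_n$ have distinct images in $G$.
Lift $\pi(x_n)$ and $\pi(g_nx_n)$ to bounded sequences $\xi_n$ and $\eta_n$ in $\cover{N}$.
Then $\eta_n = \varphi_{t_n}(g_n\xi_n)$ for times with $|t_n| \to \infty$.
By symmetry assume that $t_n \to +\infty$.

The flow uniformly contracts stable segments and expands unstable ones.
Therefore the horizontal cross-section of $g_nR$ through $g_nx_n$ converges to $y$, while the vertical one does not remain in any compact set.
(This holds after projecting to $\calO$, and hence in $\calL$.)
So $\Lambda$ meets the circle.
Also, every vertical cross-section of $g_nR$ passes close to $y$.
By Lemma~\ref{Lem:Limit}, we may take $A_R$ to be the class of $V(y)$.

Now choose a locally finite cover of $\calL$ by compact rectangles, any two of which are connected by a chain with overlapping interiors.
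Choose a further compact rectangle in each overlap.
Pass to a subsequence so that the images of all of these rectangles converge.
The limits for two overlapping rectangles share a point of the circle.
So all of the classes $A_R$ agree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Convergence}]
Apply Lemma~\ref{Lem:Attractor} to $(g_n)$ and to $(g_n^{-1})$, obtaining classes $A$ and $B$.
Suppose that $z \in S^1(\calL) - B$.
Let $U$ be a closed half-disc neighbourhood of $z$ in $\cl{\calL}$ that misses $|B|$.
By the choice of $B$, the sets $g_nU$ leave every compact subset of $\calL$.

Choose rays in $U$ ending on either side of $z$.
Join them inside $U$ by finitely many leaf segments, to form a line $\lambda$.
This cuts off a neighbourhood $U' \subset U$ of $z$.
Consider any convergent subsequence of $g_n\cl{\lambda}$.
Its limit is contained in the circle.
Applying Lemma~\ref{Lem:Limit} to each piece of $\lambda$, we find that the limit is a single point $a$.
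Since $\lambda$ meets $\calL$, we have $a \in A$.
One side of $g_n\cl{\lambda}$ shrinks to $a$, and the other eventually contains any given point of $\calL$.
The set $g_nU'$ must be the former.

Thus, after projecting to $S^2(\calL)$, the maps $g_n$ converge to $A$ uniformly on $U' \cap S^1(\calL)$.
The preimage of any compact subset of $S^2(\calL) - \{B\}$ is covered by finitely many such neighbourhoods.
\end{proof}

\section{Geometric finiteness}
\label{Sec:GeomFinite}

Suppose that we have a convergence action on a sphere $Z$.
An element is \emph{loxodromic} if it has infinite order and exactly two fixed points.
A point $z$ is \emph{parabolic} if its stabiliser is infinite and contains no loxodromic.
It is \emph{bounded parabolic} if, in addition, the stabiliser is cocompact on $Z - \{z\}$.
It is a \emph{conical limit point} if it is the repeller of a collapsing sequence $(g_n)$ for which $g_nz$ converges to a point other than the attractor.
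The action is \emph{geometrically finite} if every point is bounded parabolic or conical.

We use the following standard facts~\cite{Tuk94, Tuk98, Bow99}.
The action on ordered triples of distinct points is properly discontinuous.
A point fixed by a loxodromic has virtually cyclic stabiliser.
The stabiliser of a parabolic point acts properly discontinuously on the complement of that point.
No point is both parabolic and conical.

The next statement makes no reference to flows.

\begin{proposition}
\label{Prop:GeomFinite}
Suppose that $M$ is an oriented cusped hyperbolic three-manifold of finite volume.
Suppose that $\Gamma = \pi_1(M)$ has a convergence action on a two-sphere $Z$.
Suppose that the set $\Delta$ of cusps of $\cover{M}$ injects equivariantly into $Z$.
Then the points of $\Delta$ are bounded parabolic, and all other points are conical.
\end{proposition}

Following Tukia~\cite{Tuk98}, we work with horoballs in the space $\Theta$ of ordered triples of distinct points of $Z$.
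This space is homeomorphic to $\mathrm{PSL}(2,\CC)$.
So it is a connected six-manifold, homotopy equivalent to $\mathrm{SO}(3)$.
Since $\Gamma$ is torsion free, $\Theta/\Gamma$ is also a manifold.

\subsection{Cusps are parabolic}

Suppose that $c \in \Delta$.
Its stabiliser $\Gamma_c \cong \ZZ^2$ is not virtually cyclic, so $c$ is parabolic.
Thus $(Z - \{c\})/\Gamma_c$ is a surface with fundamental group $\ZZ^2$, which must be a torus.
So $c$ is bounded parabolic.

We also obtain a homeomorphism $f_c \colon Z \to \CC \cup \{\infty\}$, sending $c$ to $\infty$ and conjugating $\Gamma_c$ to a lattice of translations.
We choose these equivariantly, up to translations.
For $\theta \in \Theta$, let $h_c(\theta)$ be the height, in the upper half-space, of the centre of the ideal triangle with vertices $f_c(\theta)$.
The \emph{horoball} $B_c(\tau) = \{h_c \geq \tau\}$ is connected.
The function $h_c$ expresses $\Theta/\Gamma_c$ as the product of a closed connected five-manifold with $(0,\infty)$.
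If $h_c(\theta) \geq 1$, then the euclidean distances between the finite entries of $f_c(\theta)$ have a universal positive lower bound.

Here is a topological form of Shimizu's lemma.

\begin{lemma}
\label{Lem:Horoballs}
For large $\tau$, the horoballs $B_c(\tau)$ are pairwise disjoint and form a locally finite family.
\end{lemma}

\begin{proof}
Suppose that the family $B_d(1)$ is not locally finite.
Then there are distinct cusps $d_n$, all in the orbit of one cusp $c$, and triples $\theta_n \in B_{d_n}(1)$ converging to some $\theta \in \Theta$.
Fix a non-trivial $\gamma \in \Gamma_c$.
Choose $g_n$ with $g_nd_n = c$ and set $\gamma_n = g_n^{-1}\gamma g_n$.
Since $\Gamma_c$ is abelian, $\gamma_n$ does not depend on the choice of $g_n$.
The $\gamma_n$ are distinct, as they lie in distinct cusp subgroups.
We show that $\gamma_n\theta_n \to \theta$ along a subsequence, contradicting proper discontinuity.

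Let $z_n \to z$ be one of the three entries of $\theta_n \to \theta$.
If $z_n = d_n$ then $\gamma_n$ fixes $z_n$.
Otherwise choose the $g_n$ so that $g_nz_n$ stays in a compact subset of $Z - \{c\}$.
Pass to a collapsing subsequence.
At least two entries of $g_n\theta_n$ converge to the attractor.
Since $g_n\theta_n \in B_c(1)$, the attractor is $c$.
As $g_nz_n$ stays away from $c$, the repeller is $z$.
The points $\gamma g_nz_n$ also stay away from $c$.
Applying $g_n^{-1}$ gives $\gamma_nz_n \to z$, as required.

Each level set $\{h_c = 1\}$ is $\Gamma_c$--cocompact, and $\Delta/\Gamma$ is finite.
So local finiteness gives $\tau > 1$ with $h_d < \tau$ on $\{h_c = 1\}$, for all $c \neq d$.
The connected set $B_d(\tau)$ thus misses the frontier of $B_c(1)$.
It contains triples with all entries close to $d$, and these are not in $B_c(1)$.
Hence it misses $B_c(1)$.
\end{proof}

\subsection{All other points are conical}

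Fix $\tau$ as in Lemma~\ref{Lem:Horoballs}.
Remove the interiors of the horoballs from $\Theta$, and let $W$ be the quotient by $\Gamma$.
This is a six-manifold with one compact boundary component for each cusp of $M$.
It is a deformation retract of $\Theta/\Gamma$, so it is connected.

\begin{lemma}
\label{Lem:Compact}
The manifold $W$ is compact.
\end{lemma}

\begin{proof}
We take homology with coefficients in $\ZZ/2$.
Suppose that $\Gamma'$ is $\Gamma$ or a cusp subgroup.
There is a spectral sequence from $H_p(\Gamma'; H_q(\Theta))$ to $H_{p+q}(\Theta/\Gamma')$.
Its terms vanish for $q > 3$.
They also vanish for $p > 2$, since $\Gamma'$ has a two-dimensional classifying space.
As $H_3(\Theta) = \ZZ/2$, we obtain isomorphisms
\[
H_5(\Theta/\Gamma') \cong H_2(\Gamma')
\]
which are natural for the inclusions $\Gamma_c < \Gamma$.

The boundary component of $W$ at $c$ generates $H_5(\Theta/\Gamma_c)$.
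So its image in $H_5(W) \cong H_2(M)$ is the class of the corresponding cusp torus.
The cusp tori together bound a compact core of $M$.
Therefore $[\bdy W]$ vanishes in $H_5(W)$, and so $H_6(W,\bdy W) \neq 0$.
A connected six-manifold with this property is compact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:GeomFinite}]
It remains to consider $z \in Z - \Delta$.
Choose $w \neq z$ and a path $u(s)$ in $Z - \{z,w\}$ that tends to $z$ as $s \to \infty$.
For each cusp $c$, the height $h_c(w,z,u(s))$ tends to zero.
So no tail of this path of triples lies in one horoball.
By Lemma~\ref{Lem:Horoballs} there are $s_n \to \infty$ for which the triple lies in no horoball.
By Lemma~\ref{Lem:Compact} there are $g_n \in \Gamma$ so that, along a subsequence, $g_n(w,z,u(s_n))$ converges in $\Theta$.

The original triples leave every compact set.
So we may assume that the $g_n$ are distinct and collapse.
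The repeller is $z$, since otherwise $g_nz$ and $g_nu(s_n)$ would have the same limit.
So the attractor is $\lim g_nw$, which differs from $\lim g_nz$.
\end{proof}

\section{Proving the theorem}
\label{Sec:Proof}

\begin{theorem}
\label{Thm:Main}
Suppose that $\varphi$ is a pseudo-Anosov flow on a closed three-manifold $N$.
Suppose that $\kappa$ is a finite union of closed orbits and that $M = N - \kappa$ is hyperbolic of finite volume.
If $\kappa$ is empty, suppose that $\varphi$ is not an $\RR$--covered Anosov flow.
Then $S^2(\varphi,\kappa)$ is a two-sphere, on which $\pi_1(M)$ acts as a geometrically finite convergence group.
The maximal parabolic subgroups are exactly the cusp subgroups.
\end{theorem}

\begin{proof}
If $\kappa$ is empty, combine Theorem~\ref{Thm:Bounded} with Theorem~\ref{Thm:Fenley}\eqref{Itm:Uniform}, in an oriented cover.
Otherwise, pass to the cover given by Lemma~\ref{Lem:Cover}.
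There the result follows from Theorem~\ref{Thm:Sphere} and Propositions~\ref{Prop:Convergence} and~\ref{Prop:GeomFinite}.

The original group acts on the same sphere.
The convergence property passes to it from its finite-index subgroup.
Conical points remain conical, and bounded parabolic points remain bounded parabolic.
Since $\Delta$ injects into the sphere, the stabilisers of the parabolic points are the cusp subgroups.
\end{proof}

\begin{corollary}
\label{Cor:CT}
With the same hypotheses, $S^2(\varphi,\kappa)$ is equivariantly homeomorphic to $\bdy\HH^3$.
The resulting Cannon--Thurston map has countably infinite fibres over the parabolic points, and fibres of uniformly bounded size elsewhere.
\end{corollary}

\begin{proof}
Suppose that a group has two geometrically finite convergence actions on perfect metrisable compacta.
Suppose that they have the same maximal parabolic subgroups, and that these are finitely generated and fall into finitely many conjugacy classes.
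Then the compacta are equivariantly homeomorphic~\cite{Yam, Bow12}.
We apply this to $S^2(\varphi,\kappa)$ and $\bdy\HH^3$.

The fibres of the Cannon--Thurston map are the intersections of the classes with the circle.
In the cusped case they are described by Proposition~\ref{Prop:Classes}.
In the closed case they are bounded by Lemma~\ref{Lem:Shared} and Theorem~\ref{Thm:Fenley}\eqref{Itm:FitChains}.
\end{proof}

\begin{remark}
\label{Rem:Veering}
Suppose that $M$ has a finite locally veering triangulation.
In a finite cover, it is the veering triangulation of a pseudo-Anosov flow on a Dehn filling, with $\kappa$ the cores of the filling~\cite{AT, Tsa}.
Its link space is $\calL$~\cite{FSS, SS}.
Here $\calL$ has no singular points, and all of its perfect fits are at cusps.
So each tree in Proposition~\ref{Prop:Classes} has at most one edge.
Our classes meet the circle in the decomposition elements of~\cite{MSS}, and $S^2(\varphi,\kappa)$ is the veering two-sphere.
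Thus Theorem~\ref{Thm:Main} contains the main theorem of that paper.
\end{remark}

\begin{remark}
\label{Rem:Sharp}
Suppose that $\kappa$ is empty and that $\varphi$ is an $\RR$--covered Anosov flow on a hyperbolic manifold.
Then $S^2(\varphi,\kappa)$ is not Hausdorff; see the discussion of Theorem~E in~\cite{Fen16}.
So the exception in Theorem~\ref{Thm:Main} is necessary.
Also, in a convergence group every copy of $\ZZ^2$ fixes a parabolic point.
So the conclusion of the theorem forces $M$ to be atoroidal.
\end{remark}

\end{document}
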